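\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\BB{\mathbb{B}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\Rm{\mathrm{Rm}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Complements without complete Calabi-Yau metrics]
{Anticanonical complements without complete Calabi-Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tian and Yau proved that the complement of a smooth anticanonical divisor in a
Fano manifold carries a complete Calabi-Yau metric. We show that this fails for
divisors with simple normal crossings. There are counterexamples on del Pezzo
surfaces with two, three, four and five components. The complement of a nodal
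cubic in the plane carries no complete Ricci-flat K\"ahler metric at all.

Nothing is assumed about the K\"ahler class or about the metric at infinity.
The proof rests on an a priori bound for the $L^2$-norm of the curvature of a
complete Ricci-flat four-manifold in terms of its second Betti number.
\end{abstract}

\maketitle

{2020 Mathematics Subject Classification:} {\it 32Q25, 53C25, 53C26, 14J26}.

\section*{Introduction}

Soon after proving the Calabi conjecture, S.T. Yau [Y] posed the problem of
finding complete Ricci-flat K\"ahler metrics on non-compact manifolds. The basic
candidates are the complements $X\setminus D$, where $X$ is a Fano manifold and
$D\in|-K_X|$, since they carry a nowhere vanishing holomorphic volume form.
G. Tian and S.T. Yau [TY] constructed such a metric when $D$ is smooth. This left
the following question.
\vskip.2cm

\noindent {\em Does $X\setminus D$ carry a complete Calabi-Yau metric whenever
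$D$ has simple normal crossings?}
\vskip.2cm

T. Collins and Y. Li [CL] answered yes when $\dim X\ge3$ and $D$ has two
components with proportional classes. T. Collins, F. Tong and S.T. Yau [CTY]
solved a real Monge-Amp\`ere equation which provides an asymptotic model when
there are more components. In dimension two, the answer is yes for toric
boundaries, whose complement is $(\C^*)^2$. It is also yes for the affine
surfaces underlying two-dimensional Hitchin spaces [BB].

For a conic and a line in $\PP^2$, the natural model is the Ooguri-Vafa metric
(see [GW]), which is incomplete. The failure of one model does not exclude
metrics with some other behaviour at infinity, possibly with unbounded curvature.
We exclude all of them.

By a {\it Calabi-Yau metric} on a complex surface we mean a K\"ahler form
$\omega$ such that $\omega^2=\Omega\wedge\overline\Omega$ for some holomorphic
$2$-form $\Omega$, algebraic or not.
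\vskip.2cm

\noindent{\bf Theorem A.}
{\em Let $X$ be a del Pezzo surface and let $D\in|-K_X|$ be a reduced singular
curve with normal crossings.

{\rm (a)} Assume that the linear relations between the classes of the components
of $D$ in $H^2(X,\R)$ form a space of dimension one. Then $X\setminus D$ has no
complete Calabi-Yau metric.

{\rm (b)} Assume that $D$ is irreducible with $D^2\ge5$, or that $D$ has two
components whose self-intersections have negative product. Then $X\setminus D$
has no complete Ricci-flat K\"ahler metric.}
\vskip.2cm

The question above therefore has a negative answer:
\vskip.2cm

\noindent{\bf Corollary B.}
{\em For each $k\in\{2,3,4,5\}$ there is a del Pezzo surface $X$ and a simple
normal crossing divisor $D\in|-K_X|$ with $k$ components such that
$X\setminus D$ has no complete Calabi-Yau metric.

The complement of a nodal cubic in $\PP^2$ has no complete Ricci-flat K\"ahler
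metric.}
\vskip.2cm

Part (a) applies whenever $D$ has two components with proportional classes. So
the hypothesis $\dim X\ge3$ in [CL] cannot be removed for any such pair.

A Calabi-Yau metric on a surface is hyperk\"ahler. S. Sun and R. Zhang [SZ] have
determined the ends of all complete hyperk\"ahler four-manifolds {\it with
curvature in $L^2$}, and these manifolds are compactified in [CC], [CV], [CJL],
[HSVZ]. What has to be proved is that the integrability of the curvature is
automatic. This does not use the complex structure.
\vskip.2cm

\noindent{\bf Theorem C.}
{\em There is a universal constant $C$ such that every connected, oriented,
complete, non-compact Ricci-flat four-manifold $(M,g)$ satisfies
$$
\int_M|\Rm|^2\,dV\le C\,(1+b_2(M)).
$$}

Under the assumption of Euclidean volume growth, finiteness of the integral was
proved by J. Cheeger and A. Naber [CN]. Theorem C allows arbitrary collapsing. A
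topological term is then needed, as the multi-Taub-NUT metrics and the examples
of infinite topological type in [AKL] show.

The proof starts from the $\e$-regularity theorem of J. Cheeger and G. Tian [CT].
As in [CT], we apply the Chern-Gauss-Bonnet formula to domains obtained by the
chopping method of J. Cheeger and M. Gromov [CG]. The additional point is that the
Betti numbers of a well placed cut are bounded {\it linearly} by the curvature
energy of a thin shell around it. This gives an inequality between the energies of
concentric balls, which can be iterated.

Our results are confined to complex dimension two. In case (a) they do not cover
Ricci-flat K\"ahler metrics for which the flat canonical bundle has infinite
holonomy.

\section*{Notations and organization of the paper}

In sections 1 to 3, $(M,g)$ is as in Theorem C and
$$
\mu:=|\Rm|^2\,dV .
$$
We write $B(x,s)$ for the open geodesic ball, $\lambda B$ for the ball with the
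same center as $B$ and $\lambda$ times its radius, and $\BB(s)$ for the ball of
radius $s$ centered at $0$ in $\R^4$. Betti numbers are taken with real
coefficients. The letter $C$ denotes universal constants, which may change from
line to line.

We use the Bishop-Gromov inequality in the following form: a subset of $B(x,R)$
whose points are at mutual distance at least $s$ has at most $C(1+R/s)^4$
elements. We call this the {\it packing bound}.
\vskip.2cm

In {\it section 1} we cover $M$ by balls adapted to $\mu$, and count those which
meet a distance sphere (Proposition \ref{count}). In {\it section 2} we replace
the sphere by a smooth hypersurface whose geometry and topology are controlled by
this count (Proposition \ref{cut}). Theorem C is proved in {\it section 3}.
Theorem A and Corollary B are proved in {\it section 4}.

\section{The energy scale}

\subsection{An adapted covering}

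The following is the Ricci-flat case of [CT], Theorem 0.8. It holds for all radii
by scaling. No lower bound on the volume is required.

\begin{thm}[Cheeger-Tian]\label{ct}
There are universal constants $\e,C>0$ such that
$$
\mu(B(x,s))\le\e\ \Longrightarrow\ \sup_{B(x,s/2)}|\Rm|\le Cs^{-2}.
$$
\end{thm}

We fix this $\e$. Theorem C is clear if $\mu(M)\le\e$, so we assume
$\mu(M)>\e$.

\begin{defi}
The energy scale at $x\in M$ is
$$
r(x):=\sup\{s>0\ /\ \mu(B(x,s))\le\e\}.
$$
\end{defi}

The function $r$ is positive, finite and $1$-Lipschitz. Distance spheres have
measure zero, hence
\begin{equation}\label{eps}
\mu(B(x,r(x)))=\e .
\end{equation}

By Theorem \ref{ct}, $\exp_x$ is a local diffeomorphism on a ball of radius a
fixed multiple of $r(x)$. Interior regularity for the Einstein equation, applied
to the pulled back metric, gives $|\nabla^k\Rm|\le C_kr^{-2-k}$ on $M$ for every
$k$. We can thus fix a universal $a\in\,]0,1/100]$ with the following property.
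For every $x$, after choosing an orthonormal frame at $x$, the map
$$
e_x:\BB(10)\to M,\qquad v\mapsto\exp_x(a\,r(x)v)
$$
is a local diffeomorphism. The metric $(a\,r(x))^{-2}e_x^*g$ lies between one half
and twice the Euclidean metric, has universally bounded derivatives of each order,
and has injectivity radius at least $1$ at the points of $\BB(3)$. The map $e_x$
need not be injective.

Choose a maximal family of points $x_i$ such that the balls $B(x_i,ar_i/4)$ are
pairwise disjoint, where $r_i:=r(x_i)$. Set
$$
B_i:=B(x_i,ar_i),\qquad e_i:=e_{x_i}.
$$
Note that $e_i(\BB(\lambda))=\lambda B_i$ for $\lambda\le10$.

\begin{lem}\label{cover}
The balls $B_i$ cover $M$, and the family $(10B_i)$ is locally finite. Each
$10B_i$ meets at most $m$ of the balls $10B_j$, where $m$ is universal, and for
these $r_i/2\le r_j\le2r_i$.

There are smooth functions $0\le\f_i\le1$, equal to $1$ on $\overline{B_i}$ and
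supported in $2B_i$, with $|\nabla^k\f_i|\le C_kr_i^{-k}$ for every $k$.
\end{lem}

\begin{proof}
Given $x$, maximality yields an index $i$ with
$$
d(x,x_i)\le\frac a4(r(x)+r_i)\le\frac a4(2r_i+d(x,x_i)),
$$
so $x\in B_i$. The other assertions on the balls follow from the Lipschitz
property of $r$ and the packing bound.

Let $F$ be the piecewise affine function of $d(x_i,\cdot)$ which equals $1$ on
$\frac54B_i$ and $0$ outside $\frac74B_i$. Following [CG], put $s=ar_i/8$ and
$$
\f_i(x):=s^{-4}\int_{T_xM}F(\exp_xv)\,\theta(v/s)\,dv,
$$
where $\theta\ge0$ is smooth, radial, supported in the unit ball and of integral
one. This operation commutes with pull back by local isometries. On $\BB(3)$, the
function $\f_i\circ e_i$ is therefore the integral of $F\circ e_i$ against a
kernel with universally bounded derivatives. The estimates follow.
\end{proof}

\subsection{Counting the balls which meet a sphere}

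Fix $p\in M$. For $t>0$ we set
$$
E(t):=\mu(B(p,t)),\qquad
I_t:=\{i\ /\ 2B_i\text{ meets }\{d(p,\cdot)=t\}\},\qquad N(t):=\#I_t .
$$
Both $E(t)$ and $N(t)$ are finite.

The number of balls $B_i$ contained in a shell is not controlled by the energy of
the shell, because one concentration point is seen at arbitrarily many scales.
However a small ball meets few spheres, and this makes the sum over the scales
converge.

\begin{pro}\label{count}
Let $s,\delta>0$ and $R\ge s+3\delta$. There exists $t\in[s+\delta,s+2\delta]$
such that
$$
N(t)\le C\,[E(s+3\delta)-E(s)]+C(R/\delta)^4 .
$$
\end{pro}

\begin{proof}
Let $I$ be the union of the sets $I_t$ for $t\in[s+\delta,s+2\delta]$. Every
$i\in I$ satisfies $d(p,x_i)\le R+2ar_i$.

We first count the indices $i\in I$ with $r_i\ge\delta/2$. If $r_i>2R$, then
$d(p,x_i)\le2r_i/3$, so $r_i$ is comparable to $r(p)$. By the packing bound there
are at most $C$ such indices. If $\sigma\le2R$, the packing bound also shows that
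at most $C(R/\sigma)^4$ indices satisfy $\sigma\le r_i<2\sigma$. Summing over
$\sigma=2^{l-1}\delta$, $l\ge0$, we find at most $C(R/\delta)^4$ indices with
$r_i\ge\delta/2$.

Consider now, for $\sigma=2^{-l}\delta$ with $l\ge2$, the set $I(\sigma)$ of
$i\in I$ such that $\sigma\le r_i<2\sigma$. For these indices, $B(x_i,r_i)$ is
contained in
$$
A:=B(p,s+3\delta)\setminus B(p,s).
$$
By the packing bound, a point of $M$ lies in at most $C$ of the balls
$B(x_i,r_i)$, $i\in I(\sigma)$. So (\ref{eps}) gives
$$
\#I(\sigma)\le C\e^{-1}\mu(A).
$$
A given $i\in I(\sigma)$ belongs to $I_t$ only for $t$ in an interval of length
at most $4ar_i\le\sigma$. Therefore
$$
\frac1\delta\int_{s+\delta}^{s+2\delta}N(t)\,dt
\le C(R/\delta)^4+C\e^{-1}\mu(A)\sum_{l\ge2}2^{-l},
$$
and the proposition follows.
\end{proof}

\section{Cuts with controlled topology}

The goal of this section is the following variant of the chopping theorem of
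[CG]. We need property (iii), so we give the whole proof.

\begin{pro}\label{cut}
For every $t>0$ there is a compact domain $Z\subset M$, possibly empty or
disconnected, with smooth boundary $\Sigma$, such that
\begin{enumerate}
\item[(i)] $Z\supset B(p,t)\setminus\bigcup_{i\in I_t}2B_i$;
\item[(ii)] the second fundamental form $\mathrm{II}$ of $\Sigma$ satisfies
$$
\int_\Sigma\left(|\Rm|\,|\mathrm{II}|+|\mathrm{II}|^3\right)dA\le CN(t);
$$
\item[(iii)] $b_0(\Sigma)+b_1(\Sigma)\le CN(t)$.
\end{enumerate}
\end{pro}

We start with two lemmas. The first is a soft form of Y. Yomdin's quantitative
Sard theorem.

\begin{lem}\label{sard}
For all $L,\lambda>0$ there is $\eta>0$ with the following property. If $F$ is a
smooth function on $\BB(2)$ with $\|F\|_{{\mathcal C}^6}\le L$, then there is
$c\in[-\lambda,\lambda]$ such that $|F-c|+|dF|\ge\eta$ on $\overline{\BB(1)}$.
\end{lem}

\begin{proof}
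Otherwise there are functions $F_n$ for which the conclusion fails with
$\eta=1/n$. A subsequence converges in ${\mathcal C}^5_{loc}$ to a function $F$.
By Sard's theorem $F$ has a regular value $c\in[-\lambda,\lambda]$. Then
$|F-c|+|dF|$ has a positive minimum on $\overline{\BB(1)}$, which is a
contradiction for $n$ large.
\end{proof}

The second rests on M. Gromov's short basis argument [G].

\begin{lem}\label{betti}
Let $\Sigma$ be a closed Riemannian three-manifold, not necessarily connected,
with sectional curvature at least $-\kappa$. If $\Sigma$ is covered by $n$ subsets
of intrinsic diameter at most $1$, then $b_0(\Sigma)+b_1(\Sigma)\le C(\kappa)\,n$.
\end{lem}

\begin{proof}
Let $(y_j)$ be a maximal family of points at mutual distance at least $2$. It has
at most $n$ elements and meets every component, so $b_0(\Sigma)\le n$. Join $y_j$
to $y_l$ by a minimizing geodesic whenever $d(y_j,y_l)\le5$. By the Bishop-Gromov
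inequality, the resulting graph has at most $C(\kappa)n$ edges.

Divide any loop into arcs of length at most $1$, and join each division point to a
point $y_j$ by a path of length at most $2$. The loop becomes a succession of
paths of length at most $5$ between vertices of the graph. Thus $H_1(\Sigma,\Z)$
is generated by the cycles of the graph and by the loops of length at most $10$
based at the points $y_j$.

It remains to bound the number of generators of the subgroup $\Gamma$ of
$\pi_1(\Sigma,y_j)$ generated by these short loops. Choose inductively a shortest
element $\gamma_k\in\Gamma$ outside the subgroup generated by
$\gamma_1,\dots,\gamma_{k-1}$, as long as there is one. The lengths satisfy
$$
|\gamma_k|\le|\gamma_l|\le10
\quad\text{and}\quad
|\gamma_k^{-1}\gamma_l|\ge|\gamma_l|
\qquad\text{for }k<l .
$$
By Toponogov's theorem in the universal cover, the initial directions of the
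corresponding geodesic loops make mutual angles at least $\alpha(\kappa)>0$. The
process therefore stops after at most $C(\kappa)$ steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
Put $\sigma_i=-1$ if $d(p,x_i)<t$ and $\sigma_i=1$ otherwise. Set
$$
f_0:=\frac{\sum_i\sigma_i\f_i}{\sum_i\f_i},
\qquad W:=\bigcup_{i\in I_t}2B_i .
$$
By Lemma \ref{cover}, $|\nabla^kf_0|\le C_kr^{-k}$. A ball $2B_i$ with
$i\notin I_t$ lies on one side of the sphere $\{d(p,\cdot)=t\}$. Hence, outside
$W$, we have $f_0=-1$ on $B(p,t)$ and $f_0=1$ elsewhere.

Let $J$ be the set of indices $j$ such that $B_j$ meets $W$. These balls cover
$W$, and $\#J\le mN(t)$. We split $J$ into $m$ classes $J_1,\dots,J_m$ so that the
balls $10B_j$ in each class are pairwise disjoint.
\vskip.2cm

\noindent{\it Uniform transversality.}
We perturb $f_0$ one class at a time, in the manner of [CG] and [D]:
$$
f_k:=f_{k-1}-\sum_{j\in J_k}c_j\f_j,\qquad |c_j|\le\lambda_k\le\frac1{2m}.
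$$
Whatever the choices, all functions $f_k\circ e_j$ are bounded in
${\mathcal C}^6(\BB(2))$ by one universal constant $L$. Let $\eta_k$ be the
constant given by Lemma \ref{sard} for $L$ and $\lambda_k$. For $j\in J_k$ we have
$f_k=f_{k-1}-c_j$ on $B_j$. We can thus choose $c_j$ so that
\begin{equation}\label{trans}
|f_k\circ e_j|+|d(f_k\circ e_j)|\ge\eta_k\quad\text{on }\BB(1).
\end{equation}
A later step $l>k$ changes the left hand side by at most $C\lambda_l$. We choose
$\lambda_1,\lambda_2,\dots$ successively, so that this is at most $\eta_k/(2m)$
for all $k<l$. All these constants are universal, because $m$ is.

Set $f:=f_m$. It satisfies (\ref{trans}) for every $j\in J$, with a universal
$\eta>0$ on the right hand side. Moreover $|f-f_0|\le1/2$. We define
$$
Z:=\{f\le0\},\qquad\Sigma:=\{f=0\}.
$$
Then $\Sigma\subset W$, so $0$ is a regular value of $f$. We also have
$B(p,t)\setminus W\subset Z\subset B(p,t)\cup W$. Hence $Z$ is a compact domain
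with boundary $\Sigma$, and (i) holds.
\vskip.2cm

\noindent{\it Geometry of the cut.}
Fix $j\in J$. The function $f\circ e_j$ is bounded in ${\mathcal C}^6(\BB(2))$,
and its differential has norm at least $\eta$ at each of its zeros in $\BB(1)$.
By the implicit function theorem, the zero set is a graph with bounded
${\mathcal C}^2$-norm, over a three-dimensional ball of universal radius, near
each of these points. A bounded number of such graphs cover the zero set in
$\BB(1)$, and their images under $e_j$ cover $\Sigma\cap B_j$.

It follows that $\Sigma\cap B_j$ has area at most $Cr_j^3$, and that
$|\mathrm{II}|\le Cr_j^{-1}$ there. Since $|\Rm|\le Cr_j^{-2}$ on $B_j$, each
$j\in J$ contributes at most $C$ to the integral in (ii). This proves (ii).
\vskip.2cm

\noindent{\it Topology of the cut.}
The function $\tilde r:=\sum_ir_i\f_i/\sum_i\f_i$ is comparable to $r$, and
$|\nabla^k\log\tilde r|\le C_kr^{-k}$ for $k\ge1$. Give $\Sigma$ the metric induced
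by $\tilde r^{-2}g$. By the Gauss equation and the formula for a conformal change,
its sectional curvature is bounded by a universal constant.

The graphs above have bounded intrinsic diameter for the pull back of this metric.
Taking them smaller, still of universal size, we cover $\Sigma$ by at most
$CN(t)$ subsets of intrinsic diameter at most $1$. Lemma \ref{betti} gives (iii).
\end{proof}

\section{A uniform bound on the energy}

We prove Theorem C. We can assume that $b:=b_2(M)$ is finite.

\begin{pro}\label{gb}
For every $t>0$ we have $E(t)\le C\,(b+N(t))$.
\end{pro}

\begin{proof}
Let $Z$ and $\Sigma$ be given by Proposition \ref{cut}. Since $g$ is Ricci-flat,
the Chern-Gauss-Bonnet formula reads
$$
32\pi^2\chi(Z)=\mu(Z)+\int_\Sigma\beta\,dA,
\qquad|\beta|\le C\left(|\Rm|\,|\mathrm{II}|+|\mathrm{II}|^3\right).
$$
By (\ref{eps}) each ball $2B_i$ has $\mu$-mass at most $\e$. So (i) and (ii) give
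\begin{equation}\label{chi}
E(t)\le\mu(Z)+\e N(t)\le32\pi^2\chi(Z)+CN(t).
\end{equation}

As $M$ is connected and non-compact, every component of $Z$ has non-empty
boundary. Hence $b_4(Z)=0$ and $b_0(Z)\le b_0(\Sigma)$. The Mayer-Vietoris sequence
$$
H_2(\Sigma)\to H_2(Z)\oplus H_2(\overline{M\setminus Z})\to H_2(M)
$$
gives $b_2(Z)\le b+b_2(\Sigma)$. The closed three-manifold $\Sigma$ is oriented,
so $b_2(\Sigma)=b_1(\Sigma)$. Using (iii), we obtain
$$
\chi(Z)\le b_0(Z)+b_2(Z)\le b+b_0(\Sigma)+b_1(\Sigma)\le b+CN(t).
$$
We conclude by (\ref{chi}).
\end{proof}

The last step is the hole-filling argument of K.-O. Widman [W], followed by a
standard iteration.

\begin{proof}[Proof of Theorem C]
Fix $R>0$ and $R/2\le s<s'\le R$. Apply Proposition \ref{count} with
$\delta=(s'-s)/3$, and Proposition \ref{gb} at the resulting radius $t$. Since
$E(s)\le E(t)$, we get
$$
E(s)\le C_0\left[E(s')-E(s)+\left(\frac R{s'-s}\right)^4+b\right]
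$$
with $C_0$ universal. Setting $\theta:=C_0/(C_0+1)<1$, we deduce
\begin{equation}\label{hole}
E(s)\le\theta E(s')+\left(\frac R{s'-s}\right)^4+b .
\end{equation}

Choose $\tau\in\,]0,1[$ with $\theta\tau^{-4}<1$, and put $s_k:=R-\tau^kR/2$.
Applying (\ref{hole}) to the pairs $(s_k,s_{k+1})$ yields
$$
E(R/2)\le\theta^nE(R)
+\sum_{k=0}^{n-1}\theta^k\left[\frac{16\,\tau^{-4k}}{(1-\tau)^4}+b\right]
$$
for every $n$. As $E(R)$ is finite, we can let $n\to+\infty$ and find
$E(R/2)\le C(1+b)$. This bound does not depend on $R$, and the theorem follows.
\end{proof}

\section{Anticanonical complements}

\subsection{Hyperk\"ahler four-manifolds}

We say that an open manifold has {\it link} $Y$ if it is diffeomorphic to the
interior of a compact manifold with connected boundary $Y$. The group $\pi_1(Y)$
is then the fundamental group at infinity, so it only depends on the open manifold.

We use the following classification. The first assertion is [SZ], Theorem 1.2.
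The second is due to [CC] for ALG and ALH, to [CV] for ALG$^*$, and to [CJL],
[HSVZ] for ALH$^*$.

\begin{thm}\label{class}
Let $M$ be a connected, complete, non-compact, non-flat hyperk\"ahler
four-manifold with $\int_M|\Rm|^2\,dV<+\infty$. Then $M$ has one end, of type ALE,
ALF, ALG, ALH, ALG$^*$ or ALH$^*$. In the last four cases, $M$ is diffeomorphic to
the complement of a fibre in a rational elliptic surface.
\end{thm}

We also recall a consequence of the Gysin sequence. If $S$ is a rational surface
and $F\subset S$ is a curve with irreducible components $F_i$, then
\begin{equation}\label{gysin}
H^1(S\setminus F,\R)\simeq
\ker\Big(\bigoplus_i\R\,F_i\longrightarrow H^2(S,\R)\Big).
\end{equation}

\begin{cor}\label{obs}
Let $M$ be a connected, complete, non-compact, non-flat hyperk\"ahler
four-manifold with $b_2(M)<+\infty$. Then $M$ has a link $Y$, and $\pi_1(Y)$ is
virtually nilpotent. If $\pi_1(Y)$ contains $\Z^2$, then $b_1(M)=0$.
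\end{cor}

\begin{proof}
By Theorem C, we can apply Theorem \ref{class}. An ALE or ALF link is finitely
covered by $S^3$ or $S^2\times S^1$, so its fundamental group is virtually cyclic.
The other links are finitely covered by a torus or a Heisenberg nilmanifold. This
proves the first assertion.

If $\pi_1(Y)$ contains $\Z^2$, we are in one of the last four cases. The
components of a fibre are linearly independent in cohomology, by Zariski's lemma
and because the class of the fibre is not zero. So $b_1(M)=0$ by (\ref{gysin}).
\end{proof}

\subsection{Topology of the complement}

Let $(X,D)$ be as in Theorem A, and set $U:=X\setminus D$. Since $D$ is ample, it
is connected and $U$ is affine. By adjunction, $D$ is either a rational curve with
one node or a cycle of smooth rational curves $D_1,\dots,D_k$ with $k\ge2$. In the
first case, blowing up the node does not change $U$, and replaces $D$ by a cycle of
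two curves with self-intersections $D^2-4$ and $-1$.

The link $Y$ of $U$ is the boundary of a regular neighbourhood of the cycle. By
the plumbing calculus [N], it is a torus bundle over the circle. Up to conjugation
and inversion, its monodromy is
$$
A=\prod_{i=1}^k\begin{pmatrix}0&-1\\1&-D_i^2\end{pmatrix}.
$$
Thus $\pi_1(Y)=\Z^2\rtimes_A\Z$. For $k=2$ one finds
\begin{equation}\label{trace}
\operatorname{tr}A=(D_1^2)(D_2^2)-2 .
\end{equation}

\begin{lem}\label{flat}
If $b_1(U)\le1$, then $U$ has no complete flat metric.
\end{lem}

\begin{proof}
Let $\Omega_D$ be a meromorphic $2$-form on $X$ with divisor $-D$. Near a node of
$D$ it reads $h\,dz\wedge dw/(zw)$ with $h(0)\ne0$. Its integral over a small torus
$\{|z|=|w|=c\}$ is not zero, so $b_2(U)\ge1$. Since $U$ is affine,
$$
\chi(U)=1-b_1(U)+b_2(U)\ge1 .
$$
On the other hand, a complete flat manifold is homotopy equivalent to a closed
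flat manifold or to a point. It has therefore vanishing Euler characteristic, or
is contractible.
\end{proof}

\subsection{Non-existence}

\begin{proof}[Proof of Theorem A]
(a) By (\ref{gysin}), $b_1(U)=1$. Suppose $\omega$ is a complete K\"ahler metric
on $U$ with $\omega^2=\Omega\wedge\overline\Omega$. The holomorphic form $\Omega$
has constant norm, so it is parallel and the metric is hyperk\"ahler. It is not
flat by Lemma \ref{flat}. Since $b_2(U)$ is finite and $\pi_1(Y)$ contains $\Z^2$,
Corollary \ref{obs} gives $b_1(U)=0$, a contradiction.
\vskip.2cm

(b) After blowing up the node when $D$ is irreducible, $U$ is the complement of a
cycle $D_1+D_2$ in a rational surface, with $(D_1^2)(D_2^2)<0$. The intersection
matrix has determinant $(D_1^2)(D_2^2)-4\ne0$. So $b_1(U)=0$ by (\ref{gysin}), and
$H_1(U,\Z)$ is finite. By (\ref{trace}) we have $\operatorname{tr}A<-2$. Thus $A$
has an eigenvalue of modulus greater than one, and $\pi_1(Y)$ is not virtually
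nilpotent.

Suppose $U$ has a complete Ricci-flat K\"ahler metric. It is not flat by Lemma
\ref{flat}. The induced connection on $K_U$ is flat, and its holonomy is a
character of the finite group $H_1(U,\Z)$. Hence the metric is hyperk\"ahler on a
connected finite covering $U'$ of $U$.

The manifold $U'$ is the interior of a compact manifold whose boundary finitely
covers $Y$. In particular $b_2(U')$ is finite. By Corollary \ref{obs}, a subgroup
of finite index in $\pi_1(Y)$ is virtually nilpotent. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary B]
For $k=2$, take a smooth conic and a transverse line in $\PP^2$. Their classes
satisfy exactly one relation up to scale, so Theorem A (a) applies.

For $k=3,4,5$, let $X_0$ be respectively $\PP^2$, $\PP^1\times\PP^1$ and the toric
del Pezzo surface of degree $7$. Its toric boundary is a cycle of $k$ curves, one
of which, say $G$, has non-negative self-intersection. Let $X$ be the blow-up of
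$X_0$ at a point of $G$ which is not a node of the boundary. This point lies on no
$(-1)$-curve, so $X$ is a del Pezzo surface, of degree $8$, $7$ or $6$. The strict
transform $D$ of the boundary is anticanonical, has simple normal crossings, and
has $k$ components.

On $X_0$, the relations between the boundary curves form a plane, spanned by the
divisors of the characters of the torus. On $X$, the relations are those in which
$G$ has coefficient zero. They form a line, and Theorem A (a) applies again.

Finally, a nodal cubic in $\PP^2$ is irreducible with self-intersection $9$, so
the last assertion follows from Theorem A (b).
\end{proof}

\end{document}
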